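\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title[Joint eigenvalue estimates and distinct singular values]{Joint eigenvalue estimates for a random symmetric matrix and distinctness of all singular values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_n$ be a random symmetric matrix with i.i.d.\ subgaussian entries of mean $0$ and variance $1$, and fix $d$. We show that, down to exponentially small scales and up to an exponentially small error, the $d$-point correlation measure of the rescaled eigenvalues $\sqrt n\lambda_k(A_n)$ is at most $C\prod_{i<j}\min(1,|x_i-x_j|)\,dx$ on all of $\R^d$. In particular,
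\[
\PP\big(\sigma_{\min}(A_n-z_jI_n)\le\delta_jn^{-1/2},\ j=1,\dots,d\big)\le C\delta_1\cdots\delta_d+Ce^{-cn}
\]
for arbitrary real locations $z_j$ at mutual distance at least $n^{-1/2}$. It follows that all singular values of $A_n$ are distinct with probability $1-Ce^{-cn}$, which proves a conjecture of Vu in full. We also obtain the GOE repulsion exponent for every eigenvalue gap, with no smoothness assumption on the entries.
\end{abstract}

\maketitle

\section{Introduction}

Let $\zeta$ be a subgaussian random variable of mean $0$ and variance $1$, and let $A_n$ be the $n\times n$ symmetric matrix whose entries on and above the diagonal are independent copies of $\zeta$. Its eigenvalues $\lambda_1\le\dots\le\lambda_n$ have typical spacing $n^{-1/2}$. We study the probability that several of them fall into prescribed windows far shorter than this spacing. A motivating problem is \cite[Conjecture 8.5]{Vu}.

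\begin{conjecture}[Vu]\label{conj}
If $\zeta$ is uniform on $\{\pm1\}$, then the singular values of $A_n$ are pairwise distinct with probability $1-o(1)$.
\end{conjecture}

Tao and Vu \cite{TV} proved that the eigenvalues are distinct with high probability. Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS2} made the failure probability exponentially small, and proved that $\PP(\sigma_{\min}(A_n)\le\delta n^{-1/2})\le C\delta+e^{-cn}$. To exclude $\lambda_k+\lambda_l=0$, however, one needs an estimate at two locations.

The closest earlier work is that of Han \cite{Han}. For $z_1,z_2\in[-(2-\kappa)\sqrt n,(2-\kappa)\sqrt n]$ it gives
\begin{equation}\label{han}
\PP\big(\sigma_{\min}(A_n-z_jI_n)\le\delta_jn^{-1/2},\ j=1,2\big)\le C\delta_1\delta_2+2e^{-cn},
\end{equation}
provided that $|z_1-z_2|\gtrsim\sqrt n$ and that $\zeta$ satisfies a log-Sobolev assumption. For general $\zeta$ and $|z_1-z_2|\gtrsim n^{\sigma-1/2}$ the error there is $e^{-cn^{\sigma/2}}$. This yields Conjecture~\ref{conj} for the singular values away from the origin and the edge. The remaining locations, shorter distances, and three or more locations are left open in \cite{Han}. Under the extended Riemann hypothesis the conjecture follows from the irreducibility theorem of \cite{FJSS}, since an irreducible characteristic polynomial with two opposite roots forces $\tr A_n=0$.

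Our main theorem removes all of these restrictions. For $\Omega\subset\R^d$, let $\mathcal N_n(\Omega)$ be the number of tuples of distinct indices $(k_1,\dots,k_d)$ with $\sqrt n(\lambda_{k_1},\dots,\lambda_{k_d})\in\Omega$. Let $\Omega^{[t]}$ be the $t$-neighbourhood of $\Omega$ in the maximum norm, and put
\[
\mathcal V(x)=\prod_{i<j}\min(1,|x_i-x_j|).
\]

\begin{theorem}\label{main}
Let $\zeta$ have mean $0$, variance $1$ and $\|\zeta\|_{\psi_2}\le K$, and let $d\ge1$. There are $C,c>0$, depending only on $K$ and $d$, such that for every Borel set $\Omega\subset\R^d$,
\[
\E\,\mathcal N_n(\Omega)\le C\int_{\Omega^{[e^{-cn}]}}\mathcal V(x)\,dx+Ce^{-cn}.
\]
\end{theorem}

In the next three statements $\zeta$ is as above, and $C,c$ depend only on $K$ and on the integer $d$ or $\ell$.

\begin{theorem}\label{joint}
Let $0<\Delta\le1$, and let $z_1,\dots,z_d\in\R$ satisfy $|z_i-z_j|\ge\Delta n^{-1/2}$ for $i\ne j$. Then for all $\delta_1,\dots,\delta_d\ge0$,
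\[
\PP\big(\sigma_{\min}(A_n-z_jI_n)\le\delta_jn^{-1/2},\ j=1,\dots,d\big)\le C\Delta^{1-d}\delta_1\cdots\delta_d+Ce^{-cn}.
\]
\end{theorem}

Thus a bound of the form \eqref{han} holds on the whole real line, for every subgaussian law, as soon as the locations are one typical spacing apart. The number $\Delta$ may depend on $n$, so shorter distances are covered too.

\begin{theorem}\label{gaps}
For every $\ell\ge1$, $1\le k\le n-\ell$ and $\delta\ge0$,
\[
\PP\big(\lambda_{k+\ell}-\lambda_k\le\delta n^{-1/2}\big)\le C\delta^{\ell(\ell+3)/2}+Ce^{-cn}.
\]
In particular, $\PP(\min_k(\lambda_{k+1}-\lambda_k)\le\delta n^{-1})\le C\delta^2+Ce^{-cn}$.
\end{theorem}

For general subgaussian entries, such gap estimates were initiated by Nguyen, Tao and Vu \cite{NTV}. With an exponential error, the exponent $\ell$ was obtained in \cite{CJMS2}, and the exponent $\ell(\ell+1)/2$ by Song and Wang \cite{SW}, who also allow growing $\ell$ and non-identical laws. For $\ell=1$ these results are linear in $\delta$ and bound the least gap below by $n^{-3/2}$. The order $n^{-1}$ in Theorem~\ref{gaps} is that of the GOE \cite{FTW}. Optimal repulsion at very small scales was known for smooth entries \cite{ESY,BEYY}; see also \cite{Bou,Zh} for results at polynomial scales under further assumptions on the law.

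\begin{corollary}\label{vu}
For all $a,b\in\R$ and $\delta\ge0$,
\[
\PP\big(|\lambda_k+a\lambda_l-b|\le\delta n^{-3/2}\text{ for some }k\ne l\big)\le C\delta+Ce^{-cn}.
\]
Consequently the singular values $\sigma_1\ge\dots\ge\sigma_n$ of $A_n$ satisfy
\[
\PP\Big(\min_{k<n}(\sigma_k-\sigma_{k+1})\le\delta n^{-3/2}\Big)\le C\delta+Ce^{-cn},
\]
and Conjecture~\ref{conj} holds with failure probability at most $Ce^{-cn}$.
\end{corollary}

\begin{remark}[On sharpness]
The function $\mathcal V$ has the order of the bulk correlation functions of the GOE. The exponential error is necessary: for $\pm1$ entries, $d+1$ rows coincide with probability $e^{-O(n)}$, and then $0$ is a $d$-fold eigenvalue. We do not capture the additional decay caused by the small density at the edge, and we do not track the dependence of $C,c$ on $d$.
\end{remark}

\subsection{Organization and ideas of the proof}
The proof has two components.

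Sections~\ref{sec:qr} and~\ref{sec:ver} show that almost invariant subspaces of $A_n$ of bounded dimension contain no arithmetically structured vector. We follow the inversion of randomness method of Tikhomirov \cite{Tik}, in the form developed for symmetric matrices in \cite{CJMS1,CJMS2} and extended to several vectors in \cite{Han,SW}. Working with orthonormal frames treats all locations at once. Lemma~\ref{chw}, whose proof is a few lines, takes the place of the negative correlation inequalities of those papers.

Sections~\ref{sec:dec} and~\ref{sec:ball} show that, given a principal minor, $d$ delocalized eigenvalues have a bounded joint density at an exponentially small scale. We use the decoupling of quadratic forms from \cite{CTV,Ver,CJMS2}. The main new point is that the directions in which the quadratic forms have low rank are handled by non-stationary phase. As a result, neither a local semicircle law nor a bootstrap is needed. In Section~\ref{sec:end} the factor $\mathcal V$ emerges from interlacing, by a recursion over minors of the kind used in \cite{NTV,SW}.

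\subsection{Notation and conventions}
We write $|v|$ for the Euclidean norm of a vector, $\|M\|$ and $\|M\|_{\HS}$ for the operator and Hilbert--Schmidt norms, and $\|h\|_p=(\E|h|^p)^{1/p}$ for a random variable $h$. The centred Gaussian density with covariance $t^2I$ is $\gamma_t$. The vector $X\in\R^n$ has i.i.d.\ coordinates of law $\zeta$ and is independent of $A_n$, and $X_I$ is its restriction to $I$, extended by zero. Constants $C,c>0$ depend only on $K$ and on the fixed parameters. We assume that $n$ is large, since small $n$ is absorbed in $C$. An event is \emph{exponentially likely} if it fails with probability at most $Ce^{-cn}$.

\section{Quasi-randomness conditions}\label{sec:qr}

\subsection{Standard tools}
There is $K_0=K_0(K)\ge2$ such that $\|A_n\|\le\|A_{n+1}\|\le K_0\sqrt n$ is exponentially likely \cite[Section 4.4]{VerB}.

Given $m$, fix disjoint closed intervals $\mathcal I_1,\dots,\mathcal I_m\subset(-1,1)$ of positive length. Say that $A_n$ is \emph{$m$-spread} if $\|A_n\|\le K_0\sqrt n$ and each $\mathcal I_j$ contains at least $c_mn$ eigenvalues of $A_n/\sqrt n$. For small $c_m>0$ this is exponentially likely. Indeed, Wigner's theorem \cite[Section 2.1]{AGZ} gives the means of these counts. By interlacing, changing one row and column changes each count by $O(1)$, so Azuma's inequality applies. By Lagrange interpolation, every polynomial $f$ of degree less than $m$ satisfies
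\begin{equation}\label{lag}
\min_{\mathcal I_j}|f|\ge c\|f\|\quad\text{for some }j,
\end{equation}
where $\|f\|$ is the largest modulus of a coefficient.

Let $Y$ have independent centred coordinates of bounded subgaussian norm. For symmetric $N$ put $Z_N=Y^TNY-\E Y^TNY$. The Hanson--Wright inequality and its small ball form \cite[Theorem 1.1 and Corollary 2.4]{RV13} state that
\begin{align}
\PP(|Z_N|>t)&\le2\exp\big(-c\min(t^2/\|N\|_{\HS}^2,\,t/\|N\|)\big),\label{hw}\\
\sup_y\PP\big(|MY-y|\le\tfrac12\|M\|_{\HS}\big)&\le2\exp\big(-c\|M\|_{\HS}^2/\|M\|^2\big),\label{sb}
\end{align}
where in \eqref{sb} the coordinates have variance $1$.

\begin{lemma}\label{chw}
Partition the coordinates of $Y$ into sets $J_1,J_2,J_3$. Let $f\ge0$ be a function of $Y$ with $\E[f\mid Y_{J_\nu^c}]\le\mathfrak m$ for $\nu=1,2,3$. If $\|N\|\le c$, then $\E[fe^{|Z_N|}]\le C\mathfrak m\exp(C\|N\|_{\HS}^2)$.
\end{lemma}

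\begin{proof}
Let $N_3$ be the part of $N$ on $(J_1\cup J_2)^2$, let $N_2$ consist of the blocks $(1,3)$ and $(3,1)$, and let $N_1=N-N_2-N_3$. Then $Z_{N_\nu}$ does not depend on $Y_{J_\nu}$, and $\|N_\nu\|\le2\|N\|$, $\|N_\nu\|_{\HS}\le\|N\|_{\HS}$. Since $e^{|Z_N|}\le\sum_\nu e^{3|Z_{N_\nu}|}$, the expectation is at most $\mathfrak m\sum_\nu\E e^{3|Z_{N_\nu}|}$. Now integrate \eqref{hw}.
\end{proof}

\subsection{The quasi-randomness theorem}
Let $\phi$ be the characteristic function of $\zeta$, and let $\zeta'$ be an independent copy of $\zeta$. Choose $K_1=K_1(K)$ with $\E(\zeta-\zeta')^21_{|\zeta-\zeta'|\le K_1}\ge1$. Let $\tilde\zeta$ be $(\zeta-\zeta')1_{|\zeta-\zeta'|\le K_1}$ multiplied by an independent Bernoulli$(1/2)$ variable. It is symmetric and bounded, with variance in $[1/2,1]$. Put
\[
\psi(s)=\E\cos(s\tilde\zeta),\qquad D(s)=\sqrt{1-\psi(s)}=\sqrt2\,\|\sin(s\tilde\zeta/2)\|_2 .
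\]
The function $D$ plays the role of the distance to the lattice in the least common denominators of \cite{RV08,LTV}. It is even and subadditive, $D(s)\le|s|$, and $D(s)\ge c|s|$ for $|s|\le1/K_1$. Moreover,
\begin{equation}\label{psi}
|\phi|\le\tfrac12(1+|\phi|^2)\le\psi\le e^{-D^2}.
\end{equation}

Let $|w|\le1$. A \emph{$(w,\kappa)$-frame} is a matrix $V$ with $n$ rows and orthonormal columns such that
\[
n^{-1/2}A_nV=V\Theta+wu^T\quad\text{for some }\Theta,u\text{ with }\|\Theta\|,|u|\le\kappa .
\]
Given $\delta,\beta,\eta>0$, call a subspace \emph{unstructured} if each of its vectors $v$ with $\sqrt n\le|v|\le e^{\eta n}$ has at most $\delta n$ coordinates with $D(v_i)\le\beta$. Applying this to $\lceil\sqrt n/|v|\rceil v$ and using subadditivity, we see that every nonzero $v$ in the subspace with $|v|\le e^{\eta n}$ satisfies
\begin{equation}\label{nogap}
|v_i|\ge D(v_i)\ge\tfrac\beta2\min(1,|v|/\sqrt n)\quad\text{for all but $\delta n$ indices }i.
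\end{equation}
This includes a form of the no-gaps delocalization of \cite{RV16}.

\begin{theorem}\label{qr}
For all $r,\kappa,\delta$ there are $\beta,\eta>0$ with the following property. For each fixed $w$ with $|w|\le1$, it is exponentially likely, uniformly in $w$, that the range of every $(w,\kappa)$-frame with at most $r$ columns is unstructured.
\end{theorem}

The proof is in Section~\ref{sec:ver}.

\subsection{Consequences}
Fix $d$ and $r$, and take $\delta=1/100$. Let $\mu_1\le\dots\le\mu_n$ be the eigenvalues of $\sqrt nA_n$, with orthonormal eigenvectors $v_k$. Let $J=\{1,\dots,\lfloor n/2\rfloor\}$ and $Y=X_J-X_J'$, where $X'$ is an independent copy of $X$.

\begin{lemma}\label{good}
For suitable $\beta,\eta$ there is an exponentially likely event $\mathcal E$, determined by $A_n$, on which the following hold.
\begin{enumerate}
\item $A_n$ is $(r+d+1)$-spread.
\item The span of any $r$ of the vectors $v_k$ is unstructured.
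\item With probability $1-Ce^{-cn}$ the vector $Y$ is \emph{good}. This means that $|Y|\le n$ and that, for all $|S|\le r$ and all $E_1,\dots,E_d\in[-K_0n,K_0n]\setminus\{\mu_k\}$, the space
\[
\mathcal K=\operatorname{span}\{v_k\ (k\in S),\ (\sqrt nA_n-E_j)^{-1}Y\ (j\le d)\}
\]
is unstructured.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (2) is Theorem~\ref{qr} with $w=0$. Assume (1) and (2), and write $\bar A=A_n/\sqrt n$ and $w=Y/|Y|$. Let $\Pi_j$ be the spectral projection of $\bar A$ on $\mathcal I_j$. By \eqref{nogap} we have $|(v_k)_J|\ge c$, so $\E|\Pi_jY|^2\ge cn$. By \eqref{hw}, it is exponentially likely that $|Y|\le C\sqrt n$ and $|\Pi_jw|\ge c$ for all $j$. Then \eqref{lag} gives $|f(\bar A)w|\ge c$ for all monic $f$ of degree at most $r+d$.

Let $p$ be the monic polynomial with roots $\mu_k/n$ $(k\in S)$ and $E_j/n$. For $v\in\mathcal K$ we have $p(\bar A)(w-v)=f(\bar A)w$ with $f$ monic of the same degree as $p$. Since $\|p(\bar A)\|\le C$, we get $\operatorname{dist}(w,\mathcal K)\ge c$. Also $\bar A\mathcal K\subset\mathcal K+\R w$. Hence an orthonormal basis of $\mathcal K$ is a $(w,C)$-frame. Apply Theorem~\ref{qr} conditionally on $Y$, and then use Fubini's theorem and Markov's inequality.
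\end{proof}

\begin{lemma}\label{char}
There is $\alpha>0$ such that the following holds. Let $v$ lie in an unstructured space, with $|v|\le e^{\eta n}$. Let $|I|\ge n/7$, and let $h$ be a complex polynomial in $X_I$ of degree at most $l$. Then
\[
\big|\E[h\,e^{\ii\langle v,X_I\rangle}]\big|\le2^l\|h\|_2\exp\big(-\alpha\min(|v|^2,n)\big).
\]
\end{lemma}

\begin{proof}
We use the Efron--Stein decomposition. Write $e^{\ii v_jX_j}=\phi(v_j)+(e^{\ii v_jX_j}-\phi(v_j))$ and expand the product over $j\in I$. The terms are indexed by subsets $I'\subset I$ and are orthogonal, with squared norms $\prod_{j\in I'}(1-|\phi(v_j)|^2)\prod_{j\in I\setminus I'}|\phi(v_j)|^2$. Those with $|I'|>l$ are orthogonal to all polynomials of degree at most $l$. The others have total squared norm at most $2^l\prod_{j\in I}\frac12(1+|\phi(v_j)|^2)$. Conclude by \eqref{psi} and \eqref{nogap}.
\end{proof}

In Sections~\ref{sec:dec}--\ref{sec:end} we work at the scales
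\[
\epsilon=e^{-c_0n},\qquad\tau=\epsilon^2,\qquad\epsilon_1=\epsilon^{1/(2d+2)}.
\]
The constant $c_0>0$ is chosen after all other parameters. A quantity is \emph{negligible} if it is $O(\epsilon^j)$ for any prescribed $j$ once $c_0$ is small enough. For example, the exponential errors above remain negligible after multiplication by a fixed power of $1/\epsilon$.

On $\mathcal E$, let the columns of $V$ be at most $r$ of the $v_k$. Let $\gamma$ be the density of a centred Gaussian vector with independent coordinates of standard deviation at least $\epsilon^3$. Fourier inversion and Lemma~\ref{char} give
\begin{equation}\label{dens}
\sup_b\big|\E[h\,\gamma(b-V^TX_I)]\big|\le C_l\|h\|_2\qquad(|I|\ge n/7,\ \deg h\le l).
\end{equation}
Indeed, the term $e^{-\alpha|\omega|^2}$ is integrable, while the term $e^{-\alpha n}$ and the frequencies beyond $\epsilon^{-4}$ contribute a negligible amount.

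\section{Verification of quasi-randomness}\label{sec:ver}

In this section we prove Theorem~\ref{qr}. Fix $w,\kappa,\delta$. It suffices to treat frames with exactly $r$ columns.

\subsection{Compressible vectors}
As in \cite{RV08}, we first exclude vectors that are nearly sparse.

\begin{lemma}\label{inc}
For some $\delta_0,\rho_0>0$ it is exponentially likely that every unit vector $v$ in the range of a frame satisfies $|v_{T^c}|\ge\rho_0$ whenever $|T|\le\delta_0n$.
\end{lemma}

\begin{proof}
Assume that $A_n$ is $r$-spread, and put $\bar A=A_n/\sqrt n$. By induction, $\bar A^jV=V\Theta^j+\sum_{i<j}\bar A^iwu^T\Theta^{j-1-i}$. Let $p$ be the characteristic polynomial of $\Theta$. Then $p(\bar A)v=q(\bar A)w$ with $\deg q<r$ and $\|p\|,\|q\|\le C$.

Suppose that $|v_{T^c}|<\rho_0\le1/2$, where $|T|=\lfloor\delta_0n\rfloor$. Then $|p(\bar A)v_T-q(\bar A)w|\le C\rho_0$. Let $H$ and $G$ be the blocks $T^c\times T$ and $T^c\times T^c$ of $\bar A$. Iterating the identity $(\bar Ay)_{T^c}=Hy_T+Gy_{T^c}$ gives
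\begin{equation}\label{kry}
\Big|\sum_{i<r}G^iHy_i-q(G)w_{T^c}\Big|\le C\rho_0
\end{equation}
for some $y_i\in\R^T$ with $|y_i|\le C$ and $y_{r-1}=v_T$, so that $|y_{r-1}|\ge1/2$. After increasing $C$, we may take $(y_0,\dots,y_{r-1},q)$ from a fixed $\rho_0$-net of such tuples, of size $(C/\rho_0)^{r\delta_0n+r}$.

Fix $T$ and a point of the net, and condition on $G$. By interlacing, for small $\delta_0$ we may assume that $\|G\|\le K_0$ and that each $\mathcal I_j$ contains $c_rn/2$ eigenvalues of $G$. The linear map $\sqrt nH\mapsto\sum_iG^iHy_i$ has operator norm at most $Cn^{-1/2}$. Its squared Hilbert--Schmidt norm is $n^{-1}\sum_\mu|\sum_i\mu^iy_i|^2$, where $\mu$ runs over the eigenvalues of $G$. This is at least $c$, by \eqref{lag} applied to $\sum_i\mu^i\langle y_i,y_{r-1}\rangle$. So for small $\rho_0$, \eqref{sb} bounds the probability of \eqref{kry} by $2e^{-cn}$, with $c$ independent of $\delta_0$ and $\rho_0$. The union bound over $T$ and the net succeeds once $\delta_0$ is small.
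\end{proof}

Let $V$ satisfy the conclusion of the lemma, and let $x=\sqrt nV$ have rows $x_i\in\R^r$. At most $\delta_0n$ rows have $|x_i|>C_1:=\sqrt{r/\delta_0}$, and the other rows satisfy $\sum x_ix_i^T\succeq\rho_0^2nI$. Assign these rows independently to three disjoint sets, with probability $1/200$ for each set. By Chebyshev's inequality there are disjoint $T_1,T_2,T_3$, each of size at most $n/100$, such that
\[
|x_i|\le C_1\quad(i\in T:=T_1\cup T_2\cup T_3),\qquad\sum_{i\in T_\nu}x_ix_i^T\succeq4c_1nI\quad(\nu=1,2,3),
\]
where $c_1=\rho_0^2/1600$. Let $\mathbb X_T$ be the set of all $x\in\R^{n\times r}$ that satisfy $\|x\|_{\HS}^2\le4rn$ and these conditions with $2C_1,c_1$ in place of $C_1,4c_1$. For $t$ below a small constant, $\mathbb X_T$ contains the whole cube $\sqrt nV+[-t,t]^{n\times r}$.

\subsection{Inversion of randomness}
In the rest of this section, constants $C$ do not depend on the parameters $\beta,\beta_1,L$ introduced below.

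Let $\mathbb S(\omega_0,\delta,\beta)$ be the set of $x$ with $\|x\|_{\HS}^2\le4rn$ for which some $\omega\in\R^r$ with $\omega_0\le|\omega|\le e^n$ satisfies $D(\omega\cdot x_i)\le\beta$ for at least $\delta n$ indices $i$. We claim that, for large $n$,
\begin{equation}\label{vol}
\vol\mathbb S(\omega_0,\delta,\beta)\le C^n(C\beta)^{\delta n}.
\end{equation}
If $D(s)\le2\beta$, then by Markov's inequality the event $\{|\tilde\zeta|\ge1/2,\ |\sin(s\tilde\zeta/2)|\le C\beta\}$ has probability at least $c$. By Fubini's theorem, a Gaussian $g$ of standard deviation at least $\omega_0$ therefore satisfies $\PP(D(g)\le2\beta)\le C\beta$. On the ball $\|x\|_{\HS}^2\le4rn$, Lebesgue measure is at most $C^n$ times standard Gaussian measure. Now \eqref{vol} follows from a union bound over the index set and over a $\beta/(2\sqrt{rn})$-net of the vectors $\omega$, which has size at most $C^n$.

Define the concentration function
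\[
g_t(x)=\sup_y\PP\big(\|A_nx-y\|_{\HS}\le nt,\ \|A_n\|\le K_0\sqrt n\big).
\]
Covering balls by smaller balls shows that, for every fixed $C'$,
\begin{equation}\label{stab}
g_{C't}(x')\le C^ng_t(x)\qquad\text{whenever }x'-x\in[-t,t]^{n\times r}.
\end{equation}

\begin{lemma}\label{weak}
For every $L\ge1$ there is $c_L\in(0,1)$ such that, for large $n$, all $T_1,T_2,T_3$ as above and all $e^{-c_Ln}\le t\le1$,
\[
\vol\{x\in\mathbb X_T:\ g_t(x)\ge(Lt^r)^n\}\le(C/L^2)^n.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: typical rows on $T$.}
The definition of $\mathbb X_T$ forces $|T_\nu|\ge2\delta_1n$ for a constant $\delta_1>0$. For $|\omega|\le\omega_0:=1/(2C_1K_1)$ it also gives $\sum_{i\in T_\nu}D(\omega\cdot x_i)^2\ge cn|\omega|^2$. Call $x_T$ typical if, for all $\omega_0\le|\omega|\le e^n$, fewer than $\delta_1n$ indices $i\in T$ have $D(\omega\cdot x_i)\le\beta_1$. By \eqref{vol} we can choose $\beta_1=\beta_1(L)$ so that the atypical $x$ have volume at most $L^{-2n}$. Fix a typical $x_T$.

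Let $h\in\R^T$ have i.i.d.\ coordinates of law $\tilde\zeta$, and put
\[
f(h)=\exp\Big(-\frac{|\sum_ih_ix_i|^2}{2nt^2}\Big)=\E_g\exp\Big(\ii\sum_ih_i\frac{g\cdot x_i}{\sqrt nt}\Big),\qquad g\sim N(0,I_r).
\]
By \eqref{psi}, for small $c_L$,
\begin{equation}\label{row}
\E[f\mid h_{T\setminus T_\nu}]\le\E e^{-c|g|^2/t^2}+e^{-\beta_1^2\delta_1n}+\PP(|g|>\sqrt nte^n)\le Ct^r.
\end{equation}
Let $F\subset\R^T$ be a subspace of dimension $s$, with projection $\Pi_F$. Then $\E|\Pi_Fh|^2\ge s/2$. Lemma~\ref{chw}, with $N$ a small multiple of $\Pi_F$, gives
\begin{equation}\label{neg}
\E\big[f(h)\,1(|\Pi_Fh|^2<s/4)\big]\le Ct^re^{-cs}.
\end{equation}

\emph{Step 2: two independent blocks.}
Split $T^c$ into halves $U_1,U_2$, and put $k=|T|$. Let $H$ be a $U_j\times T$ matrix with i.i.d.\ entries of law $\tilde\zeta$, and define
\[
F_j=\E_H\exp\Big(-\frac{\|Hx_T\|_{\HS}^2+\|H^Tx_{U_j}\|_{\HS}^2}{2nt^2}\Big).
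\]
Bound the indicator in $g_t$ by $e^{n/2}\exp(-\|A_nx-y\|_{\HS}^2/2nt^2)$. Condition on all entries outside the blocks $U_1\times T$, $U_2\times T$ and their transposes. The first block affects only the rows of $A_nx$ in $U_1\cup T$. We integrate it first, writing the Gaussian as a Fourier integral as above. Since $|\phi|\le\psi$, the result is at most $F_1$, whatever the shift. In the same way, the second block and the rows in $U_2$ contribute at most $(\E f)^{|U_2|}$. By \eqref{row} and symmetry,
\begin{equation}\label{two}
g_t(x)\le C^nt^{rn}\min_{j=1,2}\big(t^{-r(|U_j|+k)}F_j\big).
\end{equation}

\emph{Step 3: the first moment.}
Let $m=|U_j|$, and let $h_1,\dots,h_m$ be the rows of $H$. If $x_{U_j}$ is standard Gaussian, then
\[
\E F_j=\E_H\Big[\prod_{l\le m}f(h_l)\,\det\Big(I+\frac{H^TH}{nt^2}\Big)^{-r/2}\Big].
\]
Reveal the rows in order. Let $F$ be the orthogonal complement of the rows accepted so far, and accept the next row $h$ if $F\ne0$ and $|\Pi_Fh|^2\ge\frac14\dim F$. Suppose that $\dim F=s$ at the end. The Gram determinant of the accepted rows shows that the determinant above is at least
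\[
\prod_{l=s+1}^k\frac l{4nt^2}\ge\frac{k!}{(4n)^k}\,t^{-2(k-s)}\ge C^{-n}t^{-2(k-s)}.
\]
If $s\ge1$, then at least $m-k\ge n/4$ rows were rejected, each when $\dim F\ge s$. Sum over the $2^m$ patterns of acceptance, using \eqref{neg} for rejected rows and \eqref{row} for the others. For small $c_L$ this gives
\[
\E F_j\le C^nt^{r(m+k)}\sum_{s\ge0}e^{-csn/4}t^{-rs}\le C^nt^{r(m+k)}.
\]
Given $x_T$, the variables $F_1$ and $F_2$ are independent. By \eqref{two} and Markov's inequality, the set where $g_t(x)\ge(Lt^r)^n$ has conditional Gaussian measure at most $(C/L)^{2n}$. Passing back to Lebesgue measure costs a factor $C^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{qr}]
Let $L$ be large. Let $t_*$ be the smallest power of $2$ for which Lemma~\ref{weak} applies with the parameter $L/C$, where $C$ comes from \eqref{stab}. Choose $\beta$ so that $\vol\mathbb S(1,\delta,2\beta)\le L^{-2n}$. Then choose $\eta\in(0,1)$ so that $\sqrt re^{\eta n}t_*\le\beta$ for large $n$.

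Suppose that $\|A_n\|\le K_0\sqrt n$ and that $x=\sqrt nV$ comes from a frame which satisfies Lemma~\ref{inc} but whose range is not unstructured. Choose $T_1,T_2,T_3$ as above. Let $t$ be the largest power of $2$ in $[t_*,1]$ with $g_t(x)\ge(Lt^r)^n$, and let $t=t_*$ if there is none. In both cases $t\le L^{-1/r}$ and $g_t(x)\le(2^rLt^r)^n$.

Every $x'$ in the cube $x+[-t,t]^{n\times r}$ lies in $\mathbb X_T$ and satisfies $g_t(x')\le(CLt^r)^n$, by \eqref{stab}. In the first case it also satisfies $g_t(x')\ge(Lt^r/C)^n$. In the second case it lies in $\mathbb S(1,\delta,2\beta)$. So the cube is contained in a deterministic set $\mathbb Y_{T,t}$, of volume at most $(C/L^2)^n$, on which $g_t\le(CLt^r)^n$.

Approximate $(\Theta,u)$ by a point $(\Theta',u')$ of a $t$-net of size at most $C^n$. All $x'$ in the cube satisfy
\[
\|A_nx'-\sqrt nx'\Theta'-nwu'^T\|_{\HS}\le Cnt .
\]
By Markov's inequality, for fixed $T_1,T_2,T_3,t,\Theta',u'$ the probability that such a cube exists is at most
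\[
(2t)^{-rn}\int_{\mathbb Y_{T,t}}g_{Ct}(x')\,dx'\le(C/L)^n.
\]
There are at most $C^n$ choices of these data, so a large $L$ completes the proof.
\end{proof}

\section{Decoupling and smoothness of the quadratic forms}\label{sec:dec}

In this section and the next we fix $A_n\in\mathcal E$, and all probabilities refer to $X$. We also fix a \emph{separated} point $E\in[-K_0n,K_0n]^d$, meaning that $|E_i-E_j|\ge\epsilon_1$ for $i\ne j$ and $|E_j-\mu_k|\ge\epsilon_1$ for all $j,k$. Put
\[
\xi_k=\langle X,v_k\rangle,\qquad q_k=\Big(\frac1{\mu_k-E_j}\Big)_{j\le d}\in\R^d,\qquad
\Lambda_R(\theta)=\min_{|I|\le R}\Big(\sum_{k\notin I}(\theta\cdot q_k)^2\Big)^{1/2}.
\]
For a set of indices $S$, a polynomial $W=W(X)$, $\theta\in\R^d$ and $b\in\R^S$, define
\begin{equation}\label{pth}
p_\theta(b)=e^{-\epsilon^2|\theta|^2/2}\,\E\big[W\gamma_\tau(b-\xi_S)\,e^{\ii X^TMX}\big],\qquad M=\sum_{k\notin S}(\theta\cdot q_k)v_kv_k^T.
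\end{equation}

\begin{proposition}\label{smooth}
Fix integers $a\ge d+2$, $s_0$ and $l_0$. Put $R=s_0+808a$, and take $r=R$ in the definition of $\mathcal E$. Let $|S|\le s_0$, and let $W$ be a real polynomial of degree at most $l_0$ with $\|W\|_4\le1$. Then $p_\theta=p_\theta^\sharp+p_\theta^\flat$, where
\[
\|p_\theta^\sharp\|_{C^{d+1}}+n^a\|p_\theta^\flat\|_\infty\le C(1+\Lambda_R(\theta))^{-a}.
\]
\end{proposition}

We first approximate a small quadratic phase by a polynomial.

\begin{lemma}\label{poly}
Let $s$ be large, and let $M$ be symmetric with $\|M\|_{\HS}\le s^{1/100}$. There is a polynomial $h$ of degree at most $\sqrt s$ such that $\E[f|e^{\ii X^TMX}-h|^4]\le C\mathfrak m\exp(-s^{1/4})$ for all $f,\mathfrak m$ as in Lemma~\ref{chw}.
\end{lemma}

\begin{proof}
Let $c_*$ be a small constant, $l=\lfloor s^{1/3}\rfloor$ and $b=c_*^2s^{-1/50}$. Write $M=M_0+M_+-M_-$, where $M_0$ carries the eigenvalues of modulus at most $c_*$ and $M_\pm\succeq0$ carry the others. Then $b\tr M_\pm\le c_*$. Put $y_\pm=X^TM_\pm X$ and $Z=X^TM_0X-\tr M_0$.

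The first $l$ terms of the Taylor series of $e^{\ii Z}$ approximate it with error at most $|Z|^l/l!\le2^{-l}e^{2|Z|}$. For $y_\pm$ we use the Laguerre polynomials. They satisfy $\sum_j\mathrm L_j(x)z^j=(1-z)^{-1}e^{-xz/(1-z)}$ for $|z|<1$, and $|\mathrm L_j(x)|\le e^{x/2}$ for $x\ge0$ \cite[(5.1.9), (7.21.3)]{Sz}. With $z=\ii/(\ii-b)$ we obtain
\[
e^{\ii y}=(1-z)\sum_{j\ge0}z^j\mathrm L_j(by),\qquad|z|=(1+b^2)^{-1/2}.
\]
For $y\ge0$, truncation at $j<l$ costs at most $Cb^{-1}e^{-b^2l/4}e^{by/2}$. Conjugation treats $e^{-\ii y}$.

Let $h$ be the product of the three approximations and the constant $e^{\ii\tr M_0}$. It has degree at most $6l$. Its error is at most $Ce^{-s^{0.29}}G^3$, where $G=\exp(2|Z|+by_++by_-)$. For small $c_*$, Lemma~\ref{chw} and the inequality of arithmetic and geometric means give $\E[fG^{12}]\le C\mathfrak m\exp(Cs^{1/50})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{smooth}]
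If $|\theta|>\epsilon^{-2}$, take $p_\theta^\sharp=0$. The claim then follows from $|p_\theta|\le C\tau^{-s_0}e^{-|\theta|/2}$ and $\Lambda_R(\theta)\le|\theta|^2$. So assume $|\theta|\le\epsilon^{-2}$, which gives $\|M\|_{\HS}\le\epsilon^{-3}$.

Let $S'$ consist of the $R'=808a$ indices $k\notin S$ with the largest $|\theta\cdot q_k|$. Write $M=M_1+M_2$, where $M_1$ is the sum over $S'$, and put $\Lambda=\|M_2\|_{\HS}\ge\Lambda_R(\theta)$. Let $V$ have the columns $v_k$, $k\in S$, so that $MV=0$.

\emph{Step 1: decay.} We prove that
\begin{equation}\label{sup}
\|p_\theta\|_\infty\le C(1+\Lambda)^{-101a}.
\end{equation}
Apply the Cauchy--Schwarz inequality in $X_{J^c}$, which duplicates $X_J$, and use the identity $\gamma_\tau(y)\gamma_\tau(y')=\gamma_{\sqrt2\tau}(y-y')\gamma_{\tau/\sqrt2}((y+y')/2)$. We get
\[
|p_\theta(b)|^2\le\E_{X_J,X_J'}\Big[\gamma_{\sqrt2\tau}(V^TY)\,\Big|\E_{X_{J^c}}\big[h\,\gamma_{\tau/\sqrt2}(b'-V^TX_{J^c})\,e^{2\ii\langle MY,X_{J^c}\rangle}\big]\Big|\Big].
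\]
Here $h=W(X_J+X_{J^c})W(X_J'+X_{J^c})$, and $b'$ does not depend on $X_{J^c}$. Let $\mathsf w$ and $\mathsf w'$ be the $L^4(X_{J^c})$ norms of the two factors of $h$, so that $\E\mathsf w^4\le1$.

Vectors $Y$ that are not good contribute a negligible amount. For good $Y$, the vector $V\omega+2MY$ lies in the space $\mathcal K$ of Lemma~\ref{good} and has squared norm $|\omega|^2+4|MY|^2$. By Fourier inversion and Lemma~\ref{char}, the inner expectation has modulus at most $C\mathsf w\mathsf w'$ times the sum of $e^{-\alpha|MY|^2}$ and a negligible term. By \eqref{dens}, applied to $X_J'$, and by symmetry,
\[
\E[\gamma_{\sqrt2\tau}(V^TY)\mathsf w^2\mathsf w'^2]\le\E[\gamma_{\sqrt2\tau}(V^TY)\mathsf w^4]\le C.
\]
After another use of Cauchy--Schwarz, and since $\Lambda\le\epsilon^{-3}$, the bound \eqref{sup} reduces to
\begin{equation}\label{red}
\E\big[\gamma_{\sqrt2\tau}(V^TY)e^{-\alpha|MY|^2}\big]\le C(1+\Lambda)^{-R'/2}.
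\end{equation}

For $\Lambda\le1$ this is \eqref{dens}, so let $\Lambda>1$. If $|\theta\cdot q_k|\ge\sqrt\Lambda$ for all $k\in S'$, then $|MY|^2\ge\Lambda\sum_{k\in S'}\langle v_k,Y\rangle^2$. In that case \eqref{red} follows from \eqref{dens} for the eigenvectors indexed by $S\cup S'$. Otherwise $\|M_2\|\le\sqrt\Lambda$, so $\|M_2^2\|_{\HS}\le\Lambda^{3/2}$, while $\E|M_2Y|^2\ge c\Lambda^2$ by \eqref{nogap}. Split $J$ into three nearly equal parts, and apply Lemma~\ref{chw} with $f=\gamma_{\sqrt2\tau}(V^TY)$ and $N=cM_2^2/\Lambda^{3/2}$. Its hypothesis holds with $\mathfrak m=C$, by \eqref{dens}. Thus the event $|M_2Y|^2\le\frac12\E|M_2Y|^2$ contributes at most $Ce^{-c\sqrt\Lambda}$ to \eqref{red}. Its complement contributes at most $Ce^{-c\Lambda^2}$.

\emph{Step 2: high frequencies.}
Fix a Schwartz function $\varphi$ on $\R^S$ whose Fourier transform equals $1$ on the unit ball and vanishes outside the ball of radius $2$. Put $\varphi_s(b)=s^{|S|}\varphi(sb)$. We prove that
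\begin{equation}\label{lp}
\|p_\theta-p_\theta*\varphi_s\|_\infty\le Cs^{-a}(1+\Lambda)^{-a}\qquad(1\le s\le n).
\end{equation}
If $s$ is bounded or $1+\Lambda\ge s^{1/100}$, this follows from \eqref{sup}. Otherwise it suffices to obtain the bound $Cs^{-2a}$.

Let $h$ be given by Lemma~\ref{poly} for $M_2$. Taking $f=1$ there shows that $\|h\|_4\le C$. Let $p'$ be obtained from $p_\theta$ by replacing $e^{\ii X^TM_2X}$ with $h$. H\"older's inequality, \eqref{dens} and Lemma~\ref{poly} with $f=\gamma_\tau(b-\xi_S)$ give $\|p_\theta-p'\|_\infty\le C\exp(-cs^{1/4})$.

It remains to bound the Fourier transform of $p'$ at $|\omega|\ge s$. Its modulus is at most
\[
e^{-\tau^2|\omega|^2/2}\,\big|\E[Wh\,g(\xi_{S'})e^{\ii\omega\cdot\xi_S}]\big|,\qquad g(y)=\exp\Big(\ii\sum_{k\in S'}(\theta\cdot q_k)y_k^2\Big),
\]
and $\|Wh\|_2\le C$. We show that this is $O(U^{-2})$, where $U=|\omega|^{2a+s_0}$. For $|\omega|\ge\epsilon^{-3}$ the first factor suffices. For smaller $\omega$, replace $g(y)$ by $g(y)e^{-|y|^2/U^2}$, at a cost of $CU^{-2}$. The Fourier transform of this complex Gaussian at $\omega'$ is bounded by $CU^{R'}\exp(-c\epsilon^6|\omega'|^2/U^2)$. Apply Fourier inversion in $y$, and then Lemma~\ref{char} to the span of the $v_k$ with $k\in S\cup S'$. Since $\deg(Wh)\le l_0+\sqrt s$ and $s\le n$, the resulting bound is $CU^{R'}2^{\sqrt s}e^{-\alpha|\omega|^2}$ plus a negligible term. This is $O(U^{-2})$. Integrating over $|\omega|\ge s$ proves \eqref{lp}.

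\emph{Step 3.}
Let $p_\theta^\sharp=p_\theta*\varphi_{s}$, where $s$ is the power of $2$ in $(n/2,n]$. Then \eqref{lp} bounds $p_\theta^\flat$. The dyadic piece $p_\theta*(\varphi_{2^{j+1}}-\varphi_{2^j})$ has frequencies at most $2^{j+2}$. By \eqref{lp} and Bernstein's inequality, its $C^{d+1}$ norm is at most $C2^{j(d+1-a)}(1+\Lambda)^{-a}$. Sum over $j$, and use \eqref{sup} for $p_\theta*\varphi_1$.
\end{proof}

\section{A small ball estimate at several locations}\label{sec:ball}

We now fix the parameters of Proposition~\ref{smooth}:
\[
s_0=d^2+d,\quad a_0=d^2+2d,\quad a=(d+1)a_0+d+2,\quad m_0=10d+5,\quad l_0=4m_0 .
\]
Let $\Gamma=\sum_k\xi_k^2q_kq_k^T$. Up to a factor $4$, this is the Gram matrix of the gradients of the $d$ quadratic forms $\sum_k\xi_k^2q_k$.

\begin{proposition}\label{ball}
Fix $C_0\ge1$. For $A_n\in\mathcal E$, every separated $E$ and every $t\in\R^d$, the event
\[
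\mathcal A=\Big\{\Big|\sum_k\xi_k^2q_k-t\Big|\le C_0\epsilon,\quad C_0^{-1}I\preceq\Gamma\preceq C_0I\Big\}
\]
has probability at most $C\epsilon^d$.
\end{proposition}

Put $\rho_k=1/|q_k|$ and $\hat q_k=\rho_kq_k$. Then $\epsilon_1/\sqrt d\le\rho_k\le\min_j|\mu_k-E_j|\le2K_0n$. On $\mathcal A$ we have $\sum_k\xi_k^2/\rho_k^2=\tr\Gamma\le C$, and hence $|\xi_k|\le C\rho_k$ and $|X|^2\le Cn^2$.

\subsection{Levels and pivots}
Let $L_0$ be a large constant. For $L\in\{L_0,2L_0,4L_0,\dots\}$ put
\[
S_L=\{k:\rho_k\le L\},\qquad\Sigma_L=L^{-1}I+\sum_{k\notin S_L}q_kq_k^T,\qquad T_L=\sum_{k\notin S_L}\xi_k^2\,q_k^T\Sigma_L^{-1}q_k .
\]
The \emph{level} of $X\in\mathcal A$ is the first $L$ with $|S_L|\le L^3$ and $T_L\le\sqrt L$. It is at most $Cn$, because $S_L=[n]$ for $L\ge2K_0n$.

For each $L$ there is a polynomial $W\ge0$, of degree at most $l_0$, such that
\begin{equation}\label{W}
\|W\|_4\le1,\qquad W\ge cL^{m_0}\quad\text{at every }X\in\mathcal A\text{ of level }L.
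\end{equation}
For $L=L_0$ take $W=1$. For $L>L_0$ take $W=cZ^{2m_0}$, with $Z$ defined as follows.
\begin{itemize}
\item If $|S_{L/2}|>(L/2)^3$, let $Z=|S_{L/2}|^{-1/2}\sum_{k\in S_{L/2}}(\xi_k^2-1)$. On $\mathcal A$ we have $\sum_{k\in S_{L/2}}\xi_k^2\le CL^2$, so $|Z|\ge c\sqrt L$.
\item Otherwise let $Z=T_{L/2}-\E T_{L/2}$. Here $\E T_{L/2}\le d$, and $T_{L/2}>\sqrt{L/2}$ at level $L$, so again $|Z|\ge c\sqrt L$.
\end{itemize}
In both cases $Z$ is a centred quadratic form whose matrix has Hilbert--Schmidt norm at most $d$. So its moments are bounded by \eqref{hw}, and \eqref{W} follows.

Let $X\in\mathcal A$ have level $L$. Consider the vectors $\xi_kq_k$ with $k\in S_L$ and $|\xi_k|\ge\rho_k/L^2$. Choose among them a basis of their span of maximal volume, and let $P$ be its index set. We call $P$ the set of \emph{pivots}. It has at most $d$ elements and may be empty; empty maxima are zero. By Cramer's rule, each of the vectors considered is a combination of the basis with coefficients in $[-1,1]$. The other $k\in S_L$ contribute at most $L^{-1}|\theta|^2$ to $\theta^T\Gamma\theta$. The indices $k\notin S_L$ contribute at most $T_L\,\theta^T\Sigma_L\theta$. Therefore
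\[
C_0^{-1}|\theta|^2\le CL^3\max_{k\in P}|\theta\cdot\hat q_k|^2+L^{-1}|\theta|^2+\sqrt L\,\big(L^{-1}|\theta|^2+\Lambda_{2R}(\theta)^2+2RL^{-2}|\theta|^2\big).
\]
For large $L_0$ we conclude that
\begin{equation}\label{nondeg}
|\theta|\le CL^2\Big(\max_{k\in P}|\theta\cdot\hat q_k|+\Lambda_{2R}(\theta)\Big)\qquad\text{for all }\theta\in\R^d .
\end{equation}

Let $\mathcal A_{L,P}$ be the part of $\mathcal A$ with level $L$ and pivots $P$. For each $L$, at most $CL^{3d}$ of these sets are nonempty. Since $m_0=10d+5$, Proposition~\ref{ball} will follow from
\begin{equation}\label{goal}
\PP(\mathcal A_{L,P})\le CL^{7d+4-m_0}\epsilon^d.
\end{equation}
Fix a nonempty $\mathcal A_{L,P}$. Then \eqref{nondeg} holds, and it is a deterministic statement.

Among the indices $k\notin P$ with $\rho_k\le1$, let $S_0$ consist of the $d^2$ with the smallest $\rho_k$, or of all of them if there are fewer. Put $S=P\cup S_0$ and $\rho=\min(1,\min_{k\notin S}\rho_k)$. Then
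\begin{equation}\label{gain}
\prod_{k\in S_0}\rho_k\le\rho^{d^2}.
\end{equation}

\subsection{An oscillatory integral}
For a large constant $C_2$, let $\mathcal D$ be the set of $(b,y)\in\R^S\times\R^d$ with
\[
|b_k|\le C_2\rho_k\ \ (k\in S),\qquad|b_k|\ge\frac{\rho_k}{2L^2}\ \ (k\in P),\qquad\Big|\sum_{k\in S}b_k^2q_k+y-t\Big|\le C_2\epsilon .
\]

\begin{lemma}\label{osc}
Let $f(b,y)\ge0$, and suppose that $\hat f_\theta(b)=\int f(b,y)e^{\ii\theta\cdot y}dy$ satisfies $\|\hat f_\theta\|_{C^{d+1}}\le C(1+\Lambda_R(\theta))^{-d-1}$. Then $\int_{\mathcal D}f\le CL^{7d+4}\rho^{d^2}\epsilon^d$.
\end{lemma}

\begin{proof}
Majorize the conditions on $b$ by $\chi(b)=\prod_{k\in S}\chi_k(b_k/\rho_k)$. The $\chi_k\ge0$ are smooth, bounded and supported in $[-2C_2,2C_2]$. For $k\in P$ they vanish on $[-L^{-2}/4,L^{-2}/4]$, and their $j$-th derivatives are $O(L^{2j})$. Majorize the last condition by a Gaussian of width $\epsilon$. Fourier inversion gives
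\[
\int_{\mathcal D}f\le C\epsilon^d\int\Big|\int\chi(b)\hat f_\theta(b)\exp\Big(\ii\sum_{k\in S}(\theta\cdot q_k)b_k^2\Big)db\Big|\,d\theta .
\]
For $k\in P$ substitute $b_k=\rho_ku$. The phase becomes $\rho_k(\theta\cdot\hat q_k)u^2$. Since $\rho_k\le L$ and $|u|\ge L^{-2}/4$, each integration by parts in $u$ gains a factor $CL^4/(\rho_k|\theta\cdot\hat q_k|)$. We do this $d+1$ times for the best $k$, or use the trivial bound. The inner integral is then at most
\[
CL^{4d+4}\Big(\prod_{k\in S}\rho_k\Big)(1+N(\theta))^{-d-1},\qquad N(\theta)=\max\Big(\max_{k\in P}\rho_k|\theta\cdot\hat q_k|,\ \Lambda_R(\theta)\Big).
\]

Divide $\{N\le s\}$ into at most $\prod_{k\in P}(3L/\rho_k)$ cells, on each of which every $\theta\cdot\hat q_k$ with $k\in P$ varies by at most $s$. Two points of one cell satisfy $\Lambda_{2R}(\theta-\theta')\le2s$. By \eqref{nondeg}, each cell has diameter at most $CL^2s$. Hence $\vol\{N\le s\}\le CL^{3d}s^d/\prod_{k\in P}\rho_k$. Sum over dyadic $s\ge1$ and use \eqref{gain}.
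\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition~\ref{ball}]
Let $\Sigma=\sum_{k\notin S}q_kq_k^T$ and $\|\theta\|_*=(\theta^T\Sigma\theta)^{1/2}$. We first show that
\begin{equation}\label{norms}
c(\rho/n)^d\|\theta\|_*\le\Lambda_R(\theta)\le\|\theta\|_*,\qquad\|\theta\|_*\ge\epsilon|\theta|.
\end{equation}
The upper bound holds because $|S|\le R$. Write $\theta\cdot q_k=F(\mu_k)/\prod_j(\mu_k-E_j)$, where $F(x)=\sum_j\theta_j\prod_{i\ne j}(x-E_i)$. Let $\mathfrak s=\max_{|x|\le K_0n}|F(x)|$. By \eqref{lag}, at least $cn$ eigenvalues satisfy $|F(\mu_k)|\ge c\mathfrak s$, so $\Lambda_R(\theta)\ge c\sqrt n\,\mathfrak sn^{-d}$. On the other hand $\|\theta\|_*\le\sqrt n\,\mathfrak s\rho^{-d}$, and $\mathfrak s\ge\max_j|F(E_j)|\ge c\epsilon_1^{d-1}|\theta|$. These bounds give \eqref{norms}.

Let $g,g'$ be independent standard Gaussian vectors, and put
\[
b=\xi_S+\tau g,\qquad y=\sum_{k\notin S}\xi_k^2q_k+\epsilon g'.
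\]
Let $\mathsf p(b,y)$ be the density of $(b,y)$ under the measure $W\,d\PP$, with $W$ from \eqref{W}. Its Fourier transform in $y$ is the function $p_\theta(b)$ of \eqref{pth}.

Suppose that $X\in\mathcal A_{L,P}$ and $|g|,|g'|\le1$. Then $(b,y)\in\mathcal D$. By Cauchy--Schwarz and \eqref{norms}, also $|\theta\cdot y|\le(|X|^2+1)\|\theta\|_*$ for all $\theta$. So $(b,y)$ lies in the set $\mathcal D'=\mathcal D\cap\{|\Sigma^{-1/2}y|\le Cn^2\}$, and
\begin{equation}\label{toD}
\PP(\mathcal A_{L,P})\le CL^{-m_0}\int_{\mathcal D'}\mathsf p .
\end{equation}

Let $f_1\ge0$ be the convolution of $\mathsf p$ with $\gamma_\sigma$ in the variable $b$, where $\sigma=n^{-a_0}$. Since $\sigma^{-d-1}\le n^a$, Proposition~\ref{smooth} gives
\[
\|p_\theta*\gamma_\sigma\|_{C^{d+1}}+\sigma^{-1}\|p_\theta-p_\theta*\gamma_\sigma\|_\infty\le C(1+\Lambda_R(\theta))^{-a}.
\]
Thus Lemma~\ref{osc} applies to $f_1$. By Fourier inversion and \eqref{norms}, we also have
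\[
\|\mathsf p-f_1\|_\infty\le C\sigma(n/\rho)^{d^2}(\det\Sigma)^{-1/2}.
\]
Let $f_2(b,y)$ be the centred Gaussian density in $y$ with covariance $n^4\Sigma$, constant in $b$. Lemma~\ref{osc} applies to $f_2$ as well, by \eqref{norms}. On $\mathcal D'$ we have $f_2\ge cn^{-2d}(\det\Sigma)^{-1/2}$, and hence $\mathsf p\le f_1+C\rho^{-d^2}f_2$ by the choice of $a_0$. Therefore $\int_{\mathcal D'}\mathsf p\le CL^{7d+4}\epsilon^d$. Together with \eqref{toD}, this proves \eqref{goal}.
\end{proof}

\section{Interlacing and completion of the proofs}\label{sec:end}

\subsection{Adding one row and column}
We prove the theorems for the matrix
\[
A_{n+1}=\begin{pmatrix}\zeta_0&X^T\\X&A_n\end{pmatrix}.
\]
Put $x_k=\sqrt n\lambda_k(A_{n+1})$. Using $\sqrt n$ in place of $\sqrt{n+1}$ affects only the constants. Interlacing reads $x_k\le\mu_k\le x_{k+1}$.

Say that $x_k$ is \emph{visible at $i$} if it has a unit eigenvector $u$ with $C_3^{-1}\le nu(i)^2\le C_3$. Apply Theorem~\ref{qr} with $w=0$ and $\delta=1/(4d)$ for the lower bound, and use $|u|=1$ for the upper bound. For a suitable $C_3$, it is then exponentially likely that each eigenvalue is visible at all but a fraction $1/(2d)$ of the coordinates. In that case any $d$ eigenvalues are simultaneously visible at half of the coordinates. Since the coordinates are exchangeable, we may count only tuples that are visible at the first coordinate. This costs a factor $2$ and an additive error $Ce^{-cn}$. From now on, visible means visible at the first coordinate.

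Let $\mathcal G$ be the event that $\|A_{n+1}\|\le K_0\sqrt n$, $A_n\in\mathcal E$ and $|\xi_k|\ge\sqrt{\epsilon_1}$ for all $k$. By \eqref{dens}, it is exponentially likely. An eigenvector $u=(u(1),u')$ for $x_l$ satisfies $(\sqrt nA_n-x_l)u'=-\sqrt n\,u(1)X$. So on $\mathcal G$, every visible $x_l$ satisfies
\begin{equation}\label{sep}
|x_l-\mu_k|\ge\sqrt n\,|u(1)|\,|\xi_k|\ge2\epsilon_1\qquad\text{for all }k.
\end{equation}
By interlacing, visible eigenvalues are simple and at least $4\epsilon_1$ apart.

Partition $[-K_0n,K_0n]^d$ into cubes of side between $\epsilon/2$ and $\epsilon$. For such a cube $\mathcal Q$, let $\mathcal F(\mathcal Q)$ be the event that $\mathcal G$ holds and that $\mathcal Q$ contains a tuple $(x_{k_1},\dots,x_{k_d})$ of visible eigenvalues with distinct indices. Such a tuple is unique.

\begin{proposition}\label{step}
For every cube $\mathcal Q$ we have $\PP(\mathcal F(\mathcal Q)\mid A_n)\le C\epsilon^d$.
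\end{proposition}

\begin{proof}
Let $E$ be the centre of $\mathcal Q$, and condition also on $\zeta_0$. By \eqref{sep}, the event is empty unless $A_n\in\mathcal E$ and $E$ is separated. On $\mathcal F(\mathcal Q)$, write $y_j=x_{k_j}$. The eigenvector for $y_j$ is $u_j=u_j(1)\big(1,-\sqrt n(\sqrt nA_n-y_j)^{-1}X\big)$. The first row of the eigenvalue equation and the orthonormality of the $u_j$ give
\[
\sum_k\frac{\xi_k^2}{\mu_k-y_j}=\frac{\zeta_0}{\sqrt n}-\frac{y_j}n,\qquad
\sum_k\frac{\xi_k^2}{(\mu_k-y_i)(\mu_k-y_j)}=\frac{1_{i=j}}{nu_j(1)^2}-\frac1n .
\]
By visibility, the matrix in the second identity lies between $(2C_3)^{-1}I$ and $C_3I$. Replacing $y_j$ by $E_j$ multiplies each factor $1/(\mu_k-y_j)$ by $1+O(\epsilon/\epsilon_1)$. By Cauchy--Schwarz, this changes the matrix by $O(\epsilon/\epsilon_1)$. It changes the first sum by at most $2\epsilon\sum_k\xi_k^2/(\mu_k-y_j)^2\le C\epsilon$. So $X$ belongs to the event of Proposition~\ref{ball}, with $t_j=\zeta_0/\sqrt n-E_j/n$.
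\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{main}]
We use induction on $d$. Let $E$ be the centre of a cube $\mathcal Q$, and relabel so that $E_1\le\dots\le E_d$. On $\mathcal F(\mathcal Q)$, interlacing and \eqref{sep} give distinct indices $k_j$ with $\mu_{k_j}\in[E_j,E_{j+1}]$ for $j<d$. This is an event for $A_n$ alone.

Let $\mathcal J=\{j<d:E_{j+1}-E_j\le1\}$. Apply the induction hypothesis to $A_n$ and the box $\prod_{j\in\mathcal J}[E_j,E_{j+1}]$, or the trivial bound if $\mathcal J$ is empty. The probability of the event is at most
\[
C\prod_{j\in\mathcal J}(E_{j+1}-E_j)\prod_{\substack{i<j\\i,j\in\mathcal J}}\min(1,E_{j+1}-E_i)+Ce^{-cn}=C\mathcal V(E)+Ce^{-cn}.
\]
The equality holds because $E_{j+1}-E_i>1$ whenever $i\le j<d$ and one of $i,j$ is not in $\mathcal J$.

By Proposition~\ref{step}, $\PP(\mathcal F(\mathcal Q))\le C\epsilon^d(\mathcal V(E)+e^{-cn})$. The function $\mathcal V$ varies by $O(\epsilon)$ on $\mathcal Q$. Summing over the cubes that meet $\Omega$, we bound the expected number of tuples in $\Omega$ by
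\[
C\int_{\Omega^{[\epsilon]}}\mathcal V(x)\,dx+Cn^d(\epsilon+e^{-cn}).
\]
This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{joint}]
The case $d=1$ follows from Theorem~\ref{main} applied to an interval. In general, discard the conditions with $\delta_j\ge\Delta/2$. If all of them are of this kind, keep one and use the case $d=1$. Otherwise the remaining intervals $[\sqrt nz_j-\delta_j,\sqrt nz_j+\delta_j]$ are disjoint, so they contain rescaled eigenvalues with distinct indices. Apply Theorem~\ref{main} to their product. Each of the at most $d-1$ discarded conditions satisfies $1\le2\delta_j/\Delta$, which gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gaps}]
We may assume that $\delta\le1$. Take $d=\ell+1$. If $x_{k+\ell}-x_k\le\delta$, then $\mu_{k+\ell-1}-\mu_k\le\delta$, and the tuple $(x_k,\dots,x_{k+\ell})$ lies in $[\mu_k-\delta,\mu_k+\delta]^d$. This box is determined by $A_n$ and meets at most $C(1+\delta/\epsilon)^d$ cubes. The reduction to visible tuples and Proposition~\ref{step} give
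\[
\PP(x_{k+\ell}-x_k\le\delta)\le C(\delta+\epsilon)^{\ell+1}\,\PP(\mu_{k+\ell-1}-\mu_k\le\delta)+Ce^{-cn}.
\]
Induction on $\ell$ yields the exponent $2+3+\dots+(\ell+1)=\ell(\ell+3)/2$. The bound on the least gap follows from a union bound over $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{vu}]
Apply Theorem~\ref{main} with $d=2$ to
\[
\Omega=\big\{x\in[-K_0n,K_0n]^2:\ |x_1+ax_2-\sqrt n\,b|\le\delta/n\big\}.
\]
This set is convex, with area $O(\delta)$ and perimeter $O(n)$. So its $e^{-cn}$-neighbourhood has area $O(\delta+ne^{-cn})$. Since $\|A_n\|\le K_0\sqrt n$ is exponentially likely, the first claim follows. The singular values are the numbers $|\lambda_k|$, so the second claim follows by taking $a=\pm1$ and $b=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGZ} G. Anderson, A. Guionnet, O. Zeitouni, \emph{An introduction to random matrices}, Cambridge University Press, 2010.
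\bibitem{Bou} P. Bourgade, Extreme gaps between eigenvalues of Wigner matrices, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{BEYY} P. Bourgade, L. Erd\H os, H.-T. Yau, J. Yin, Fixed energy universality for generalized Wigner matrices, \emph{Comm. Pure Appl. Math.} 69 (2016).
\bibitem{CJMS1} M. Campos, M. Jenssen, M. Michelen, J. Sahasrabudhe, The singularity probability of a random symmetric matrix is exponentially small, \emph{J. Amer. Math. Soc.} 38 (2025).
\bibitem{CJMS2} M. Campos, M. Jenssen, M. Michelen, J. Sahasrabudhe, The least singular value of a random symmetric matrix, \emph{Forum Math. Pi} 12 (2024).
\bibitem{CTV} K. Costello, T. Tao, V. Vu, Random symmetric matrices are almost surely nonsingular, \emph{Duke Math. J.} 135 (2006).
\bibitem{ESY} L. Erd\H os, B. Schlein, H.-T. Yau, Wegner estimate and level repulsion for Wigner random matrices, \emph{Int. Math. Res. Not.} (2010).
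\bibitem{FTW} R. Feng, G. Tian, D. Wei, Small gaps of GOE, \emph{Geom. Funct. Anal.} 29 (2019).
\bibitem{FJSS} A. Ferber, V. Jain, A. Sah, M. Sawhney, Random symmetric matrices: rank distribution and irreducibility of the characteristic polynomial, \emph{Math. Proc. Cambridge Philos. Soc.} 174 (2023).
\bibitem{Han} Y. Han, Repeated singular values of a random symmetric matrix and decoupled singular value estimates, arXiv:2504.15992.
\bibitem{LTV} G. Livshyts, K. Tikhomirov, R. Vershynin, The smallest singular value of inhomogeneous square random matrices, \emph{Ann. Probab.} 49 (2021).
\bibitem{NTV} H. Nguyen, T. Tao, V. Vu, Random matrices: tail bounds for gaps between eigenvalues, \emph{Probab. Theory Related Fields} 167 (2017).
\bibitem{RV08} M. Rudelson, R. Vershynin, The Littlewood--Offord problem and invertibility of random matrices, \emph{Adv. Math.} 218 (2008).
\bibitem{RV13} M. Rudelson, R. Vershynin, Hanson--Wright inequality and sub-gaussian concentration, \emph{Electron. Commun. Probab.} 18 (2013).
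\bibitem{RV16} M. Rudelson, R. Vershynin, No-gaps delocalization for general random matrices, \emph{Geom. Funct. Anal.} 26 (2016).
\bibitem{SW} Z. Song, H. Wang, The eigenvalue gap of inhomogeneous symmetric discrete random matrix, arXiv:2503.08139.
\bibitem{Sz} G. Szeg\H o, \emph{Orthogonal polynomials}, 4th ed., American Mathematical Society, 1975.
\bibitem{TV} T. Tao, V. Vu, Random matrices have simple spectrum, \emph{Combinatorica} 37 (2017).
\bibitem{Tik} K. Tikhomirov, Singularity of random Bernoulli matrices, \emph{Ann. of Math.} 191 (2020).
\bibitem{Ver} R. Vershynin, Invertibility of symmetric random matrices, \emph{Random Structures Algorithms} 44 (2014).
\bibitem{VerB} R. Vershynin, \emph{High-dimensional probability}, Cambridge University Press, 2018.
\bibitem{Vu} V. Vu, Recent progress in combinatorial random matrix theory, \emph{Probab. Surv.} 18 (2021).
\bibitem{Zh} A. Zhang, Quantitative gap universality for Wigner matrices, arXiv:2507.20442.
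\end{thebibliography}

\end{document}
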